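\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{oss}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{Bol's inequality for $Q$-curvature\\ and conical metrics on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Bol's volume inequality for normal conformal metrics on $\R^n$, $n\ge 3$, whose $Q$-curvature is bounded from above. No symmetry is assumed and an arbitrary singular part is allowed. As a consequence we determine which conical singularities of negative order are carried by a conformal metric of constant positive $Q$-curvature on $S^n$. We also classify the metrics with two singular points and obtain sharp Onofri-type inequalities.
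\end{abstract}

\section{Introduction}
Let $e^{2u}|dx|^2$ be a conformal metric on $\R^2$ with Gaussian curvature at most one. A classical consequence of Bol's isoperimetric inequality \cite{Bol} is that
\begin{equation}\label{bol2}
\int_{\R^2}e^{2u}dx\ge 4\pi .
\end{equation}
If the curvature is allowed to exceed the area element by a measure of mass $2\pi\beta$, Alexandrov's version of the inequality gives the lower bound $4\pi(1-\beta)$ (see \cite{Ban}). Estimates of this kind are a basic tool for the Liouville equation, for example in the classification of its entire solutions \cite{CL}.

In this paper we prove the same bounds in dimension $n\ge3$, where the Gaussian curvature is replaced by the $Q$-curvature, defined by
$$
(-\Delta)^{\frac n2}u=Q\,e^{nu}.
$$
The unit sphere has $Q=(n-1)!$. We set $\gamma_n=\frac{(n-1)!}{2}|S^n|$, so that $(-\Delta)^{n/2}\log\frac1{|x|}=\gamma_n\delta_0$. A function $u$ is called \emph{normal} if
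\begin{equation}\label{normal}
u(x)=\int_{\R^n}\log\frac{1+|y|}{|x-y|}\,d\sigma(y)+c
\end{equation}
for a constant $c$ and a finite signed measure $\sigma$, its \emph{curvature measure}. For a smooth metric this means $\gamma_n\,d\sigma=Qe^{nu}dx$. We will write
$$
\mu=\frac{e^{nu}}{|S^n|},\qquad \lambda=\int_{\R^n}\mu\,dx,
$$
so that the condition $Q\le (n-1)!$ reads $\sigma\le 2\mu\,dx$.

Without normality there is no analogue of \eqref{bol2}: Chang and Chen \cite{CC} found metrics with $Q\equiv(n-1)!$ and arbitrarily small volume. Normal metrics with $Q\equiv(n-1)!$ and finite volume are round (\cite{Lin}, \cite{WX}, \cite{Xu}). Li and Wei \cite{LW} raised the problem of proving $\lambda\ge1$ for normal metrics with $Q\le(n-1)!$, and solved it under additional hypotheses, in particular for radial metrics. Radial metrics with a singular point were treated by Ghosh and Hyder \cite{GH}; see \cite{JLW} for other comparison theorems involving $Q$. To our knowledge the general case has remained open. We prove:

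\begin{teo}\label{main}
Let $n\ge3$ and let $u$ be normal with $\lambda<\infty$. If $\beta$ is the total mass of the positive part of $\sigma-2\mu\,dx$, then
$$
\int_{\R^n}e^{nu}dx\ge(1-\beta)\,|S^n|.
$$
Equality holds if and only if $\sigma=2\mu\,dx+\beta\delta_a$ for some $a\in\R^n$. In particular, a normal metric with $Q\le(n-1)!$ has volume at least $|S^n|$, with equality only if it is round.
\end{teo}

Our proof combines symmetrization with the Kazdan--Warner identity of a dilation. On $S^2$ Mancini \cite{Man} used such an identity to exclude solutions of singular Liouville equations, and then obtained the best constants in Onofri-type inequalities from concentration at the strongest singularity. The identity has a sign only if the singular points are fixed by the dilation, so it applies to one point or to two antipodal points. We observe that this position can always be reached. The curvature bound implies a nonlocal bound for $-\Delta u$. This bound survives Schwarz symmetrization, which moves the whole singular part to the origin. To symmetrize we combine Talenti's level set argument \cite{Tal} with Riesz's inequality; related mass comparisons are used for aggregation equations in \cite{KY}.

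The equality case in theorem \ref{main} leads to the equation
\begin{equation}\label{one}
(-\Delta)^{\frac n2}u=(n-1)!\,e^{nu}+\gamma_n\beta\,\delta_0,\qquad\text{that is}\qquad \sigma=2\mu\,dx+\beta\delta_0 .
\end{equation}
Its solutions were classified in \cite{PT} for $n=2$, and uniqueness for $n=1$ is proved in \cite{AL}. For $n\ge3$, existence and asymptotic behaviour were studied in \cite{HMM} and \cite{KL}, and the case $n=4$ in \cite{FM}. We obtain uniqueness in every dimension.

\begin{teo}\label{class}
Let $n\ge3$ and $\beta<1$. Equation \eqref{one} has a radial normal solution of finite volume, which is unique up to the dilations $u\mapsto u(R\,\cdot)+\log R$. If $0<\beta<1$ there are no other normal solutions of finite volume. If $\beta=0$ the same holds up to translations.
\end{teo}

In the last section we turn to the sphere. Let $P$ be the conformally covariant operator of order $n$ on $S^n$, which multiplies spherical harmonics of degree $l$ by $l(l+1)\cdots(l+n-1)$. Fix distinct points $p_1,\dots,p_m\in S^n$ and numbers $1>\beta_1\ge\dots\ge\beta_m>0$. The metric $e^{2v}g_0$ has $Q$-curvature $(n-1)!$ and conical singularities of order $-\beta_i$ at $p_i$ when
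\begin{equation}\label{conic}
Pv+(n-1)!=(n-1)!\,e^{nv}+\gamma_n\sum_{i=1}^m\beta_i\delta_{p_i},\qquad v,\ e^{nv}\in L^1(S^n).
\end{equation}
For $n=2$ and $m\ge3$, Troyanov \cite{Tr} gave a sufficient condition for solvability, and Luo and Tian \cite{LT} proved that it is necessary. The sufficiency extends to higher dimension (see \cite{Maa}, \cite{FM}), and Fang and Ma \cite{FM} proved non-existence on $S^4$ for two unequal singularities. Theorem \ref{main} gives necessity for any number of points in any position.

\begin{teo}\label{LuoTian}
Let $n\ge3$. Equation \eqref{conic} has a solution if and only if one of the following holds:
\begin{itemize}
\item[i.] $\beta_1<\beta_2+\dots+\beta_m$ and $\beta_1+\dots+\beta_m<2$;
\item[ii.] $m=2$ and $\beta_1=\beta_2$.
\end{itemize}
In case ii.\ the metric is unique up to the conformal dilations fixing $p_1$ and $p_2$.
\end{teo}

Luo and Tian also proved uniqueness in case i.\ for $n=2$. We do not obtain this for $n\ge3$.

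When the first singularity dominates the others we find the best constant in the corresponding Onofri-type inequality. Let $G_p(\xi)=c_n-\log|\xi-p|$, where $|\cdot|$ is the norm of $\R^{n+1}$ and $c_n$ is chosen so that $G_p$ has mean zero, and put
$$
h=\exp\Big(n\sum_{i=1}^m\beta_iG_{p_i}\Big).
$$

\begin{teo}\label{onofri}
Let $n\ge3$ and $\beta_1\ge\beta_2+\dots+\beta_m$. Then for all $w\in H^{n/2}(S^n)$
$$
\log\fint_{S^n}h\,e^{n(w-\ov w)}\le\frac{n}{2(n-1)!\,(1-\beta_1)}\fint_{S^n}wPw+C_{n,\beta_1}+n\sum_{i\ge2}\beta_iG_{p_i}(p_1),
$$
where $C_{n,\beta}$ is defined in \eqref{const}. The additive constant is optimal. It is attained if and only if $m=2$ and $\beta_1=\beta_2$.
\end{teo}

This extends to $S^n$, and to arbitrary configurations of points, the inequalities of \cite{Man} for singularities of negative order.

\section{Preliminaries and a Kazdan--Warner identity}
From now on $n\ge3$ and $K(x)=|x|^{-2}$. We denote by $E^*$ the ball centred at $0$ with the same measure as $E$, and by $f^*$ the symmetric decreasing rearrangement of $f$. If $0<|E|<\infty$, then
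\begin{equation}\label{bath}
\int_EK(x-y)\,dx\le\int_{E^*}K(x)\,dx\qquad\forall\;y\in\R^n,
\end{equation}
with equality only if $E$ is a ball centred at $y$, up to a null set. We will also use Riesz's inequality and Lieb's description of its equality cases (\cite{LL}, Theorems 3.7 and 3.9).

\begin{prop}\label{riesz}
Let $f,g\ge0$ be integrable and not identically zero, and let $k\ge0$ be radial and non-increasing. Then
$$
\iint f(x)k(x-y)g(y)\,dx\,dy\le\iint f^*(x)k(x-y)g^*(y)\,dx\,dy .
$$
If $k$ is strictly decreasing and the two sides are equal and finite, then $f=f^*(\cdot-a)$ and $g=g^*(\cdot-a)$ for some $a\in\R^n$.
\end{prop}

Differentiating \eqref{normal} in the sense of distributions, we get
\begin{equation}\label{deriv}
\nabla u(x)=-\int\frac{x-y}{|x-y|^2}\,d\sigma(y),\qquad-\Delta u=(n-2)\,K*\sigma .
\end{equation}
By the Cauchy--Schwarz inequality, $|\nabla u|^2\le|\sigma|(\R^n)\,K*|\sigma|$. Hence \eqref{bath} shows that $|\nabla u|^2$ and $\Delta u$ are integrable on every set of finite measure.

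The next identity is known (see \cite{Xu}, \cite{HMM}). We include its short proof.

\begin{prop}\label{KW}
Let $\beta\in\R$ and let $u$ be a normal solution of \eqref{one} with $\lambda<\infty$. Then $u\in C^1(\R^n\setminus\{0\})$ and $\lambda=1-\beta$.
\end{prop}
\begin{proof}
For the regularity we argue as in \cite{BM}. Given $p>n$, write $\mu=\mu_1+\mu_2$, where $\mu_1$ is bounded with compact support, $\mu_2\ge0$ and $0<2p\|\mu_2\|_1<1$. By Jensen's inequality,
$$
\exp\Big(2np\int\log\frac{1+|y|}{|x-y|}\,\mu_2(y)\,dy\Big)\le\int\Big(\frac{1+|y|}{|x-y|}\Big)^{2np\|\mu_2\|_1}\frac{\mu_2(y)}{\|\mu_2\|_1}\,dy,
$$
and the right-hand side is locally integrable. Thus $\mu\in L^p_{loc}(\R^n\setminus\{0\})$, and $u$ is $C^1$ away from $0$ by \eqref{deriv}.

Let $\chi\in C_c^\infty(\R)$ be equal to $1$ near $0$, and set $X(x)=\chi(R^{-1}\log|x|)\,x$ for $R\ge1$. Using $\nabla\mu=n\mu\nabla u$ and \eqref{deriv}, and symmetrizing in $x$ and $y$, we find
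\begin{multline*}
0=\int\dv(\mu X)\,dx=\int\mu\dv X\,dx-n\beta\int\mu\,\frac{X\cdot x}{|x|^2}\,dx\\
-n\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\,\mu(x)\mu(y)\,dx\,dy .
\end{multline*}
The Lipschitz constant of $X$ is bounded independently of $R$. Letting $R\to\infty$, dominated convergence gives $n\lambda-n\beta\lambda-n\lambda^2=0$.
\end{proof}

\section{A lower bound for the volume}
In this section we prove theorem \ref{main}. Let $u$ be normal with $\lambda<\infty$, and let $\omega$ be the positive part of $\sigma-2\mu\,dx$, so that
\begin{equation}\label{hyp}
\sigma\le2\mu\,dx+\omega,\qquad\omega(\R^n)=\beta .
\end{equation}
For $t\in\R$ we define
$$
E_t=\{u>t\},\qquad V(t)=|E_t|,\qquad\Phi(t)=\int_{E_t}(-\Delta u)\,dx .
$$
Since $e^{nu}$ is integrable, $V(t)$ is finite. We denote by $r(t)$ the radius of $E_t^*$.

\begin{lemma}\label{talenti}
For almost every $t$ one has $\ |S^{n-1}|^2\,r(t)^{2n-2}\le-V'(t)\,\Phi(t)$.
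\end{lemma}
\begin{proof}
For $s>0$ let $\Psi=s^{-1}\min\{(u-t)_+,s\}$. This function is bounded, belongs to $H^1(\R^n)$ and vanishes outside $E_t$. Let $\chi_R$ be a cut-off function for $B_R$ with $|\nabla\chi_R|\le C/R$. By mollification, $\chi_R\Psi$ is an admissible test function for $-\Delta u$. The term containing $\nabla\chi_R$ is at most $\frac CR\int_{E_t}|\nabla u|$, so as $R\to\infty$ we obtain
$$
\frac1s\int_{\{t<u\le t+s\}}|\nabla u|^2dx=\int\Psi\,(-\Delta u)\,dx .
$$
The right-hand side tends to $\Phi(t)$ as $s\to0$. By the isoperimetric inequality, the coarea formula and the Cauchy--Schwarz inequality,
\begin{align*}
\Big(\frac1s\int_t^{t+s}|S^{n-1}|\,r(\tau)^{n-1}d\tau\Big)^2&\le\Big(\frac1s\int_{\{t<u\le t+s\}}|\nabla u|\,dx\Big)^2\\
&\le\frac{V(t)-V(t+s)}{s}\cdot\frac1s\int_{\{t<u\le t+s\}}|\nabla u|^2dx .
\end{align*}
It remains to let $s\to0$ at a point where the monotone function $V$ is differentiable.
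\end{proof}

We compare $\Phi(t)$ with the flux of the radial vector field
$$
Z(x)=\beta\,\frac{x}{|x|^2}+2\int\frac{x-y}{|x-y|^2}\,\mu^*(y)\,dy .
$$
It is continuous away from $0$, because $\mu^*$ is bounded outside every neighbourhood of $0$. We write $z(|x|)=x\cdot Z(x)$. Since $\dv Z=(n-2)K*(2\mu^*+\beta\delta_0)$, we have
\begin{equation}\label{flux}
|S^{n-1}|\,r^{n-2}z(r)=(n-2)\int_{B_r}K*(2\mu^*+\beta\delta_0)\,dx>0 .
\end{equation}

\begin{lemma}\label{compare}
If $V(t)>0$, then
$$
\Phi(t)\le|S^{n-1}|\,r(t)^{n-2}z(r(t)).
$$
If equality holds for one such $t$, there exists $a\in\R^n$ such that $\mu=\mu^*(\cdot-a)$ and $\sigma=2\mu\,dx+\beta\delta_a$.
\end{lemma}
\begin{proof}
By \eqref{deriv}, \eqref{hyp}, proposition \ref{riesz} and \eqref{bath},
$$
\frac{\Phi(t)}{n-2}\le2\int_{E_t}K*\mu\,dx+\int_{E_t}K*\omega\,dx\le2\int_{E_t^*}K*\mu^*dx+\beta\int_{E_t^*}K\,dx .
$$
All these integrals are finite, and the estimate follows from \eqref{flux}.

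Suppose that equality holds. Since $K>0$, the first inequality forces $\sigma=2\mu\,dx+\omega$. By proposition \ref{riesz}, $E_t$ is a ball centred at some point $a$ and $\mu=\mu^*(\cdot-a)$. Finally, equality in \eqref{bath} must hold for $\omega$-almost every $y$, so $\omega=\beta\delta_a$.
\end{proof}

The symmetrized density need not solve any equation. However, the computation behind the Kazdan--Warner identity still applies to it.

\begin{lemma}\label{virial}
$\displaystyle\int\mu^*(x)\,z(|x|)\,dx=\beta\lambda+\lambda^2$.
\end{lemma}
\begin{proof}
By Newton's theorem, the mean of $y\mapsto|x-y|^{2-n}$ over any sphere centred at $0$ is at most $|x|^{2-n}$. By H\"older's inequality, the mean of $|x-y|^{-1}$ is then at most $|x|^{-1}$. Therefore
$$
I=\iint\frac{x\cdot(x-y)}{|x-y|^2}\,\mu^*(x)\mu^*(y)\,dx\,dy
$$
converges absolutely. Exchanging $x$ and $y$ and adding, we get $2I=\lambda^2$. The integral in the statement equals $\beta\lambda+2I$.
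\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Since $|S^{n-1}|\,r(t)^n=nV(t)$, lemmas \ref{talenti} and \ref{compare} give
\begin{equation}\label{ode}
nV(t)\le-V'(t)\,z(r(t))\qquad\text{for almost every $t$ with }V(t)>0 .
\end{equation}
Define $u^*$ by $\mu^*=e^{nu^*}/|S^n|$. The image of the Lebesgue measure under $u^*$ is the Stieltjes measure $-dV$. If $t=u^*(x)$ is not an atom of $-dV$, then $r(t)=|x|$, because $\{u^*>t\}\subseteq B_{|x|}\subseteq\{u^*\ge t\}$. Moreover $-V'(t)\,dt$ is dominated by the non-atomic part of $-dV$. Multiplying \eqref{ode} by $e^{nt}/|S^n|$ and integrating over $\{V>0\}$, we obtain
$$
\lambda=\int\frac{ne^{nt}}{|S^n|}\,V(t)\,dt\le\int\frac{e^{nt}}{|S^n|}\,z(r(t))\,\big(-V'(t)\big)\,dt\le\int\mu^*(x)\,z(|x|)\,dx .
$$
By lemma \ref{virial}, $\lambda\le\beta\lambda+\lambda^2$. As $\lambda>0$, this is $\lambda\ge1-\beta$.

If $\lambda=1-\beta$, then \eqref{ode} is an equality for almost every $t$ with $V(t)>0$. For such $t$ we have $-V'(t)>0$, so equality holds in lemma \ref{compare}. We conclude that
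\begin{equation}\label{rigid}
\sigma=2\mu\,dx+\beta\delta_a\quad\text{and}\quad u\text{ is radial about }a .
\end{equation}
Conversely, if $\sigma=2\mu\,dx+\beta\delta_a$, then $\lambda=1-\beta$ by proposition \ref{KW}. For $\beta=0$ such a metric is round, by \cite{Xu} or by theorem \ref{class} below.
\end{proof}

\begin{oss}
The opposite comparison fails: there are smooth normal metrics with $Q\ge(n-1)!$ and volume larger than $|S^n|$.
\end{oss}
Indeed, fix $s>1$ and let
$$
U_\pm=\log\frac{2\eps}{\eps^2+|x\mp e_1|^2},\qquad u=s(U_++U_-)+\log\frac2\eps .
$$
Then $u$ is normal and $Q=(n-1)!\,s\,(e^{nU_+}+e^{nU_-})e^{-nu}$. With $y=(x-e_1)/\eps$ one has
$$
u-U_+=-(s-1)\log(1+|y|^2)+s\log\frac{4}{\eps^2+|x+e_1|^2}.
$$
On $\{x_1\ge0\}$ the last term is at most $s\log4$, and it tends to $0$ uniformly for bounded $y$ as $\eps\to0$. Hence $e^{nu}\le s\,e^{nU_+}$ there for small $\eps$, and by symmetry $Q\ge(n-1)!$ on $\R^n$. By Fatou's lemma the lower limit of the volume is at least $2\int2^n(1+|y|^2)^{-ns}dy$, which is close to $2|S^n|$ when $s$ is close to $1$.

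\section{Solutions with one singular point}
In the variable $t=\log|x|$, radial solutions of \eqref{one} are equilibria of a one-dimensional problem with a convex interaction. Let $\theta,\theta'$ be independent and uniformly distributed on $S^{n-1}$, and let $\pi:\R^n\to\R^2$ be an orthogonal projection. We set
$$
A=\log|\pi\theta|,\qquad A'=\log|\pi\theta'|,\qquad W(t)=\tfrac12\,\E\,|t+A-A'| .
$$
The variable $A$ has a density and a finite mean. Thus $W$ is even and $C^1$, the function $W(t)-|t|/2$ is bounded, and $W'$ is odd and non-decreasing, with limits $\pm\frac12$ at $\pm\infty$.

\begin{lemma}\label{kernel}
If $|x|=e^t$, the mean of $\log|x-y|$ over the sphere $|y|=e^s$ is $\frac{t+s}2+W(t-s)$.
\end{lemma}
\begin{proof}
The mean equals $\E\log|Y|$ with $Y=e^t\theta-e^s\theta'$. The law of $Y$ is rotation invariant, so $\E\log|Y|=\E\log|\pi Y|-\E A$. Given $A$ and $A'$, the directions of $\pi\theta$ and $\pi\theta'$ are independent and uniform on the circle. The mean value formula for the logarithm in the plane then gives
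$$
\E\log|\pi Y|=\E\max\{t+A,\,s+A'\}=\tfrac{t+s}2+\E A+W(t-s).\qedhere
$$
\end{proof}

For $\lambda>0$ we consider the functional
$$
\mathcal E_\lambda(\psi)=\int_\R\psi\log\psi\,dt+n\lambda\iint W(t-s)\psi(t)\psi(s)\,dt\,ds
$$
on probability densities with finite first moment, and the equation
\begin{equation}\label{1d}
(\log\psi)'=-2n\lambda\,W'*\psi,\qquad\psi>0,\qquad\int_\R\psi\,dt=1 .
\end{equation}

\begin{lemma}\label{exist}
$\mathcal E_\lambda$ has a minimum point $\psi_\lambda$. It solves \eqref{1d}, and $\log\psi_\lambda(t)+n\lambda|t|$ is bounded.
\end{lemma}
\begin{proof}
By translation invariance we may consider densities with median $0$. These satisfy $\iint|t-s|\psi(t)\psi(s)\ge\frac12\int|t|\psi$. Moreover $\int\psi\log\psi\ge-\eps\int|t|\psi-C_\eps$ for every $\eps>0$, by Jensen's inequality. Hence a minimizing sequence has bounded first moments and bounded entropy, and a subsequence converges weakly in $L^1$ to a probability density $\psi$. Both terms of $\mathcal E_\lambda$ are lower semicontinuous along such a sequence, so $\psi$ is a minimum point.

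Let $\tilde\psi$ be the probability density proportional to $e^{-2n\lambda W*\psi}$, and let $\nu=\tilde\psi-\psi$. Expanding the quadratic term we find
$$
0\le\mathcal E_\lambda(\tilde\psi)-\mathcal E_\lambda(\psi)=-\int\psi\log\frac{\psi}{\tilde\psi}\,dt+n\lambda\iint W(t-s)\nu(t)\nu(s)\,dt\,ds .
$$
If $N$ is the primitive, vanishing at $\pm\infty$, of the convolution of $\nu$ with the law of $A$, the double integral equals $-\int N^2dt$. Hence the relative entropy of $\psi$ with respect to $\tilde\psi$ vanishes, and $\psi=\tilde\psi$. Both assertions follow, since $W*\psi-|t|/2$ is bounded.
\end{proof}

The next proof is a direct form of McCann's displacement convexity \cite{McC}.

\begin{lemma}\label{unique}
Any two solutions of \eqref{1d} differ by a translation.
\end{lemma}
\begin{proof}
Let $\psi$ be a solution. Since $(\log\psi)'\to\mp n\lambda$ at $\pm\infty$, it decays exponentially. Let $T:(0,1)\to\R$ be the inverse of its distribution function, and put $y=\psi\circ T=1/T'$. Then $y(0)=y(1)=0$ and
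$$
y'(p)=-2n\lambda\int_0^1W'\big(T(p)-T(q)\big)\,dq .
$$
In particular $y'(0)=-y'(1)=n\lambda$, so $y(p)$ is comparable to $p(1-p)$. Integrating, and using that $W'$ is odd, we get
$$
y(p)=2n\lambda\int_0^p\!\!\int_p^1W'\big(T(b)-T(a)\big)\,db\,da .
$$
Now take two solutions, with corresponding functions $T_i$ and $y_i$, and let $D_i=T_i(b)-T_i(a)$. We multiply the difference of the two identities by $T_1'-T_2'$ and integrate over $(0,1)$. Fubini's theorem applies because $W'$ is bounded and $T_i'\le C/(p(1-p))$. We obtain
$$
-\int_0^1\frac{(y_1-y_2)^2}{y_1y_2}\,dp=2n\lambda\iint_{a<b}\big(W'(D_1)-W'(D_2)\big)(D_1-D_2)\,da\,db\ge0 .
$$
Thus $y_1=y_2$, and $T_1-T_2$ is constant.
\end{proof}

\begin{proof}[Proof of theorem \ref{class}]
By proposition \ref{KW}, every normal solution of finite volume has $\lambda=1-\beta$ and is $C^1$ away from $0$. To a radial function $u\in C^1(\R^n\setminus\{0\})$ with this volume we associate the probability density
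$$
\psi(t)=\lambda^{-1}|S^{n-1}|\,e^{nt}\mu(e^t),\qquad\text{so that}\qquad(\log\psi)'=n+n\,x\cdot\nabla u .
$$
The function $u$ is a normal solution of \eqref{one} if and only if its gradient is given by \eqref{deriv} with $\sigma=2\mu\,dx+\beta\delta_0$. Differentiating the formula of lemma \ref{kernel} in $t$, we see that this is equivalent to
$$
x\cdot\nabla u=-\beta-2\lambda\Big(\frac12+W'*\psi\Big)=-1-2\lambda\,W'*\psi,
$$
which is \eqref{1d}. Dilations of $u$ correspond to translations of $\psi$, so the first statement follows from lemmas \ref{exist} and \ref{unique}.

If $0\le\beta<1$, any normal solution of finite volume realizes equality in theorem \ref{main}. By \eqref{rigid} it is radial about a point $a$, and $a=0$ if $\beta>0$.
\end{proof}

We can now define the constant in theorem \ref{onofri}:
\begin{equation}\label{const}
C_{n,\beta}=n\,c_n+\log\frac{|S^{n-1}|}{|S^n|}-\mathcal E_{1-\beta}(\psi_{1-\beta}).
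\end{equation}

\begin{oss}
For $n=2$ one has $W(t)=|t|/2$, $\psi_\lambda(t)=\lambda/(2\cosh^2\lambda t)$ and $c_2=\log2-\frac12$. Then \eqref{const} gives $-\log(1-\beta)$, the value found in \cite{Man}.
\end{oss}

\section{Conical metrics and Onofri's inequalities on $S^n$}
We recall from \cite{Be} that the kernel of $P$ consists of the constants, that $PG_p=\gamma_n(\delta_p-|S^n|^{-1})$, and that
\begin{equation}\label{beckner}
\log\fint e^{n(w-\ov w)}\le\frac{n}{2(n-1)!}\fint wPw\qquad\forall\;w\in H^{n/2}(S^n).
\end{equation}
Let $x,y,a_i$ be the images of $\xi,\eta,p_i$ under the stereographic projection from $p_1$, and let $\jp x=(1+|x|^2)^{1/2}$. Then
\begin{equation}\label{chord}
|\xi-\eta|=\frac{2|x-y|}{\jp x\jp y},\qquad|\xi-p_1|=\frac2{\jp x}.
\end{equation}

\begin{lemma}\label{stereo}
Let $\tau$ be a measure on $S^n$ of total mass $2$, let $v\in L^1(S^n)$, and put $u(x)=v(\xi)+\log\frac{2}{1+|x|^2}$. Then $Pv+(n-1)!=\gamma_n\tau$ if and only if $u$ is normal and its curvature measure is the image of the restriction of $\tau$ to $S^n\setminus\{p_1\}$.
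\end{lemma}
\begin{proof}
The equation is equivalent to $v(\xi)=-\int\log|\xi-\eta|\,d\tau(\eta)+c$. When we insert \eqref{chord}, the terms $\log\jp x$ add up to $2\log\jp x$ and cancel with the conformal factor. What remains is \eqref{normal}, with a different constant.
\end{proof}

The projection maps the measure $e^{nv}dv_{g_0}$ to $e^{nu}dx$. For $\lambda>0$ we introduce the functional
$$
J_\lambda(w)=\frac{n}{2(n-1)!\,\lambda}\fint wPw-\log\fint h\,e^{n(w-\ov w)} .
$$
A critical point, normalized by $\fint he^{nw}=1$, solves $Pw=(n-1)!\,\lambda\,(he^{nw}-1)$. Then the function $v=w+\sum_i\beta_iG_{p_i}+\frac1n\log\lambda$ satisfies $\fint e^{nv}=\lambda$ and
\begin{equation}\label{EL}
Pv+(n-1)!=(n-1)!\,e^{nv}+\gamma_n\sum_{i=1}^m\beta_i\delta_{p_i}+\frac{\gamma_n}{|S^n|}\Big(2-2\lambda-\sum_{i=1}^m\beta_i\Big).
\end{equation}

\begin{proof}[Proof of theorem \ref{LuoTian}]
Let $v$ solve \eqref{conic}, and put $\lambda=\fint e^{nv}$ and $\beta=\sum_{i\ge2}\beta_i$. Integrating the equation gives $2\lambda+\beta_1+\beta=2$, so $\sum_i\beta_i<2$. By lemma \ref{stereo}, $u$ is normal with
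$$
\sigma=2\mu\,dx+\sum_{i\ge2}\beta_i\delta_{a_i}.
$$
Theorem \ref{main} yields $1-\frac12(\beta_1+\beta)\ge1-\beta$, that is $\beta_1\le\beta$. If equality holds, the singular part of $\sigma$ is a single atom, so $m=2$. Hence i.\ or ii.\ holds.

In case ii., existence and uniqueness follow from theorem \ref{class} and lemma \ref{stereo}, after translating $a_2$ to the origin.

In case i.\ we repeat Troyanov's argument. The number $\lambda=1-\frac12\sum_i\beta_i$ lies in $(0,1-\beta_1)$, so we can choose $q$ with $\beta_1<1/q<1-\lambda$. Then $h\in L^q$, and the conjugate exponent satisfies $q'<1/\lambda$. By H\"older's inequality and \eqref{beckner},
$$
\log\fint h\,e^{n(w-\ov w)}\le C+\frac{n\,q'}{2(n-1)!}\fint wPw ,
$$
so $J_\lambda$ is coercive on functions of mean zero. By \eqref{beckner} and Rellich's theorem, $w\mapsto\fint he^{nw}$ is sequentially weakly continuous. Thus $J_\lambda$ has a minimum point, and \eqref{EL} reduces to \eqref{conic}.
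\end{proof}

\begin{proof}[Proof of theorem \ref{onofri}]
Let $\lambda=1-\beta_1$ and $b=\beta_1-\sum_{i\ge2}\beta_i\ge0$. We have to compute $\sup(-J_\lambda)$, and we use the duality of \cite{Be} and \cite{CaL}. Call $f\ge0$ admissible if $\fint f=1$ and $f\in L^p(S^n)$ for some $p>1$. For admissible $f$ and $\ov w=0$, Jensen's inequality and completion of the square give
\begin{gather*}
\fint f\Big(nw+\log\frac hf\Big)\le\log\fint he^{nw},\\
n\fint fw-\frac{n}{2(n-1)!\,\lambda}\fint wPw\le n\lambda\fint\!\!\fint G_\eta(\xi)f(\xi)f(\eta).
\end{gather*}
The first is an equality when $f$ is proportional to $he^{nw}$, and the second when $w(\xi)=2\lambda\fint G_\eta(\xi)f(\eta)$. Therefore $\sup(-J_\lambda)=\sup D$, where
$$
D(f)=\fint f\log\frac hf+n\lambda\fint\!\!\fint G_\eta(\xi)f(\xi)f(\eta),
$$
and a maximum point of $D$ produces a minimum point of $J_\lambda$.

Let $\rho$ be the probability density on $\R^n$ defined by $f(\xi)=|S^n|\,(\jp x^2/2)^n\rho(x)$. It belongs to $L^p(\R^n)$ and $\int\rho\log\jp x\,dx<\infty$, so all the integrals below converge. From \eqref{chord} we obtain
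\begin{equation}\label{dual}
\begin{split}
D(f)=\Lambda&-\int\rho\log\rho\,dx-n\lambda\iint\log|x-y|\,\rho(x)\rho(y)\,dx\,dy\\
&-n\int\Big(\sum_{i\ge2}\beta_i\log|x-a_i|+b\log\jp x\Big)\rho\,dx,
\end{split}
\end{equation}
where $\Lambda=nc_n-\log|S^n|+n\sum_{i\ge2}\beta_iG_{p_i}(p_1)$. Now we use $\jp x\ge|x|$ and the formula
$$
-\log|x|=\int_0^\infty\big(1_{\{|x|<r\}}-1_{\{1<r\}}\big)\frac{dr}r .
$$
Applying for each $r$ proposition \ref{riesz} and the inequality $\int_{B_r(a)}\rho\le\int_{B_r}\rho^*$, we get $D(f)\le\Lambda-\mathcal F(\rho^*)$, where
$$
\mathcal F(\rho)=\int\rho\log\rho\,dx+n\lambda\iint\log|x-y|\,\rho(x)\rho(y)\,dx\,dy+n\beta_1\int\rho\log|x|\,dx .
$$
If $\rho$ is radial and $\psi(t)=|S^{n-1}|e^{nt}\rho(e^t)$, then lemma \ref{kernel} and $\lambda+\beta_1=1$ give $\mathcal F(\rho)=\mathcal E_\lambda(\psi)-\log|S^{n-1}|$. Hence, by lemma \ref{exist} and \eqref{const},
\begin{equation}\label{upper}
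\sup D\le C_{n,\beta_1}+n\sum_{i\ge2}\beta_iG_{p_i}(p_1),
\end{equation}
which is the inequality in the statement.

To see that \eqref{upper} is an equality we concentrate at $p_1$. Let $\rho$ be the radial density corresponding to $\psi_\lambda$, and let $\rho_R=R^{-n}\rho(\cdot/R)$. By lemma \ref{exist}, the associated function $f_R$ on $S^n$ is bounded except for two singularities of order $|\xi\mp p_1|^{-n\beta_1}$, so it is admissible. We have $\mathcal F(\rho_R)=\mathcal F(\rho)$, and as $R\to\infty$
$$
\int\rho_R\log\frac{|x-a_i|}{|x|}\,dx\to0,\qquad\int\rho_R\log\frac{\jp x}{|x|}\,dx\to0 .
$$
By \eqref{dual}, $D(f_R)$ converges to the right-hand side of \eqref{upper}.

If $m=2$ and $\beta_1=\beta_2$, then $b=0$ and the density $\rho(\cdot-a_2)$ attains this value. Conversely, suppose that $J_\lambda$ has a minimum point. By \eqref{EL} and lemma \ref{stereo}, there is a normal function $u$ of volume $(1-\beta_1)|S^n|$ such that
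$$
\sigma-2\mu\,dx=\sum_{i\ge2}\beta_i\delta_{a_i}+\frac{b}{|S^n|}\Big(\frac{2}{1+|x|^2}\Big)^ndx .
$$
This is a positive measure of mass $\beta_1$, so equality holds in theorem \ref{main} and the measure is a single atom. Thus $b=0$ and $m=2$, which means $\beta_1=\beta_2$.
\end{proof}

\end{document}
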